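\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}
\setlist[enumerate]{label=\normalfont(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sch}{Sch}
\newcommand{\an}{\mathrm{an}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
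\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\der}{\partial}
\newcommand{\dz}{\mathrm{d}_0}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Model completeness for the differential field of transseries with Pfaffian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the valued differential field of transseries has a model complete expansion by all functions definable in the Pfaffian closure of $\R_{\an}$.
More generally, $H_T$-fields have a model companion whenever $T$ is a model complete o-minimal theory that defines exponentiation and is differentially algebraic over a power bounded reduct.
The last hypothesis cannot be dropped: we construct an exponentially bounded o-minimal theory $T$ whose $H_T$-fields have no model companion.
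\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
The field $\T$ of logarithmic-exponential transseries is tame in two ways.
As an ordered valued differential field it is model complete, by Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH17}.
It also has a natural expansion $\T_{\an,\exp}$ to an elementary extension of the o-minimal structure $\R_{\an,\exp}$~\cite{DMM97}.
Kaplan~\cite{Kap20} proved that the differential field $\T$ stays model complete when $\exp$ is added, with or without the restricted sine and cosine.
His proof uses the special way in which the logarithm interacts with the valuation.
We give a different method, which replaces $\exp$ by all functions in the Pfaffian closure of $\R_{\an}$, in the sense of Speissegger~\cite{Spe99}.

\begin{theoremA}[Theorem~\ref{thm:T}]\label{A}
Let $\cR$ be the Pfaffian closure of $\R_{\an}$, or any reduct of it that expands $\R_{\an,\exp}$, in a language in which $\cR$ is model complete.
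Then $\T_{\an,\exp}$ expands to an elementary extension of $\cR$ in which the derivation satisfies the chain rule for all $C^1$-functions definable in $\cR$.
Every such expansion, with its derivation and valuation, is model complete.
\end{theoremA}

Let $T$ be a complete o-minimal theory of real closed fields with additional structure.
An \emph{$H_T$-field} is a model of $T$ with a derivation that satisfies the chain rule and makes it an $H$-field.
Kaplan studied these structures in~\cite{Kap23}, where he set the goal of showing that they have a model companion whenever $T$ is model complete.
We reach this goal for the exponential theories that are \emph{differentially algebraic} over a power bounded reduct $T_0$.
This means that the partial derivatives of any one definable function have finite rank in the sense of $T_0$; see Definition~\ref{def:da}.
An $H_T$-field is \emph{closed} if it is $\omega$-free, newtonian, and satisfies a Hensel scheme (N) for the functions definable in $T_0$.

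\begin{theoremA}[Theorem~\ref{thm:main}]\label{B}
Suppose that $T$ is model complete, defines exponentiation, and is differentially algebraic over a power bounded reduct $T_0$.
Then the theory of closed $H_T$-fields is the model companion of the theory of $H_T$-fields, and the model completion of the theory of $\omega$-free $H_T$-fields.
It has two completions.
If $T_0$ is the theory of real closed fields, then \textup{(N)} is redundant.
\end{theoremA}

The case $T=\Th(\R_{\exp})$ gives the model completeness of $\T$ with $\exp$ proved in~\cite{Kap20}, and the case $T=\Th(\R_{\an,\exp})$ was conjectured in~\cite{Kap23}.
Unlike the exponential results of~\cite{Kap23}, Theorem~\ref{B} does not require $T$ to be generated by $\exp$ over a power bounded theory.
It applies to the Pfaffian closure of every polynomially bounded o-minimal expansion of $\R$ with analytic cell decomposition.

One would like to have Theorem~\ref{B} for all model complete $T$.
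That statement is false.

\begin{theoremA}[Lemma~\ref{lem:expbdd} and Theorem~\ref{thm:counter}]\label{C}
There is an exponentially bounded o-minimal expansion of $\R_{\an,\exp}$, with model complete theory $T$, such that the theory of $H_T$-fields has no model companion.
\end{theoremA}

\subsection*{Strategy and outline}
The axiom $f>\cO\Rightarrow f'>0$ is a convex condition on the derivation.
In Section~\ref{sec:cuts} we deduce that a cut determines the o-minimal type of all derivatives of its realizations, unless it is realized in an extension of finite rank.
For equations of order one, related intermediate value arguments appear in~\cite{vdD00,Kap23}.

Extensions of finite rank need more work, because in the exponential case they are usually not immediate.
In Section~\ref{sec:pb} we use $T_0$ to reduce to a class of cuts that we call \emph{round}.
Several results there are o-minimal versions of results in~\cite[Chapters~13 and~14]{ADH17}.
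Section~\ref{sec:round} treats round cuts for arbitrary $T$, using a theorem of Freni~\cite{Fre24} to control the residue field.
Our scheme (N) is close in spirit to the $T^\der$-henselianity of Kaplan and Pynn-Coates~\cite{KP23}.

Sections~\ref{sec:ext} and~\ref{sec:mc} prove Theorem~\ref{B}, following the case division of~\cite[Chapter~16]{ADH17} and~\cite{Kap20}.
Section~\ref{sec:T} proves Theorem~\ref{A}.
Section~\ref{sec:counter} proves Theorem~\ref{C} by averaging derivations.
It relies on the recent theorem of Chernikov, Kaplan, and Padgett~\cite{CKP26} that analytic Abel functions of $\exp$ generate o-minimal structures, and it is independent of Sections~\ref{sec:pb}--\ref{sec:T}.

\section{Preliminaries}\label{sec:prelim}
Our notation for valued differential fields is that of~\cite{ADH17}.
Thus $\cO$, $\fo$, $\Gamma$, and $C$ are the valuation ring, maximal ideal, value group, and constant field of $K$, with subscripts for other fields.
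We put $f^\dagger=f'/f$, $\psi(vf)=v(f^\dagger)$ for $vf\neq0$, and $\Psi=\psi(\Gamma^{\neq})$.
We write $K\langle y\rangle$ for $K(y,y',\ldots)$, and $F[y]$ for $F(y,y',\ldots,y^{(n)})$ when $F$ is a function of $n+1$ variables.

\subsection{O-minimal theories}
Throughout, $T$ is a complete o-minimal $\cL$-theory extending the theory of real closed fields.
We add a symbol for each $\emptyset$-definable function.
If $T$ is model complete, these symbols have existential definitions, so this does not affect our theorems.
The words \emph{definable}, \emph{type}, \emph{independent}, and \emph{rank}, and the operator $\dcl$, refer to $\cL$, never to the derivation or the valuation.
We call $T$ \textbf{exponential} if it defines exponentiation.
If $u$ is independent over $K\models T$, we identify elements of $\dcl(K,u)$ with germs at $u$ of $K$-definable functions, so they have partial derivatives of all orders.

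A \textbf{cut} over $K$ is a nonalgebraic $1$-type.
Let $\cO$ be a $T$-convex valuation ring of $K$.
The cut of $a$ is \textbf{weakly immediate} if $v(a-K)$ has no largest element.
Equivalently, it is given by a nest of valuation balls with empty intersection in $K$.
In that case $v(a-K)$ is a downward closed subset of $\Gamma$ that depends only on the cut.

\begin{fact}\label{fact:val}
Let $K\subseteq L$ be models of $T$, let $\cO_L$ be $T$-convex, and put $\cO=\cO_L\cap K$.
\begin{enumerate}
\item\label{val1} \cite{DL95} The rank of the residue field extension is at most the rank of $L$ over $K$.
If $L=\dcl(K,y)$ with $\cO<y<K^{>\cO}$, then the $T$-convex extensions of $\cO$ to $L$ are the convex hull of $\cO$ and $\{f:|f|<K^{>\cO}\}$.
\item\label{val2} \cite{Fre24} Suppose $L=\dcl(K,y)$ with $y$ weakly immediate over $K$.
Then no element of $L$ lies between $\cO$ and $K^{>\cO}$, so $\cO_L$ is uniquely determined, and the residue field does not grow.
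If $T$ is power bounded, then $L$ is an immediate extension of $K$.
\item\label{val3} \cite{vdD97} If $T$ is power bounded with field of exponents $\Lambda$, then $\dim_\Lambda(\Gamma_L/\Gamma)$ is at most the rank of $L$ over $K$.
\end{enumerate}
\end{fact}

A \textbf{$T$-derivation} is a map satisfying the chain rule for all $\emptyset$-definable $C^1$-functions.
We recall three facts from~\cite[Section~2]{FK21}.
The constants form a model of $T$.
For each $K$-definable $C^1$-function $F$ there is a $K$-definable $F^\der$ with $F(u)'=F^\der(u)+\nabla F(u)\cdot u'$ in all extensions.
Finally, a $T$-derivation on $K$ extends uniquely to $\dcl(K,u)$ with arbitrarily prescribed values on an independent tuple $u$.

A \textbf{pre-$H_T$-field} is a model of $T$ with a $T$-derivation and a $T$-convex valuation ring that make it a pre-$H$-field.
It is an \textbf{$H_T$-field} if moreover $\cO=C+\fo$.
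The language for these structures is $\cL\cup\{\der,\preceq\}$.
If $T$ is exponential, the pre-$H$-field axioms reduce to
\begin{equation}\label{eq:H}
f>\cO\ \Longrightarrow\ f'>0.
\end{equation}
Indeed, let $f\preceq1$ and $0\neq g\prec1$, and put $h=\log|1/g|$.
Applying~\eqref{eq:H} to $\log h\pm f$ gives $f'\preceq h^\dagger\prec h'=-g^\dagger$, which is the remaining axiom.

\subsection{$H$-fields}
An element $\phi>0$ is \textbf{active} if $v\phi\in\Psi^\downarrow$.
The derivation $\phi^{-1}\der$ is then small on every pre-$H$-field extension.
Put $\omega(z)=-2z'-z^2$.
An ungrounded $H$-field is \textbf{$\omega$-free} if for every $f$ there is $g\succ1$ with $f-\omega(-g^{\dagger\dagger})\succeq(g^\dagger)^2$.
We call an $H$-field \textbf{$H$-closed} if it is $\omega$-free, newtonian, and Liouville closed.

\begin{fact}[{\cite[Sections~9.2, 11.5, and~11.7]{ADH17}}]\label{fact:omega}
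Let $K$ be a real closed $H$-field with asymptotic integration.
Then $\Psi^\downarrow=(\Gamma^<)'$ has no supremum in $\Gamma$, and $\psi(\alpha)+\alpha>\Psi$ for all $\alpha>0$.
There is a decreasing sequence $(\ell_\rho)$, coinitial in $K^{>\cO}$, such that the following hold for $\gamma_\rho=\ell_\rho^\dagger$, $\lambda_\rho=-\gamma_\rho^\dagger$, and $\omega_\rho=\omega(\lambda_\rho)$.
\begin{enumerate}
\item The sequence $(v\gamma_\rho)$ is strictly increasing and cofinal in $\Psi$.
For $\rho'>\rho$ we have $\lambda_{\rho'}-\lambda_\rho\sim\gamma_{\rho+1}$ and $\omega_{\rho'}-\omega_\rho\sim\gamma_{\rho+1}^2$.
\item\label{om2} If $\Psi<vz<(\Gamma^>)'$ in a pre-$H$-field extension, then $\lambda_\rho\leadsto-z^\dagger$.
This applies to $z=\ell'$ when $\Gamma^<<v\ell<0$.
If $\lambda_\rho\leadsto\lambda$ in an immediate $H$-field extension, then $\omega_\rho\leadsto\omega(\lambda)$.
\item $K$ is $\omega$-free if and only if $(\omega_\rho)$ has no pseudolimit in $K$.
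\end{enumerate}
Every $\omega$-free $H$-field has asymptotic integration, and its $H$-subfields $E$ with $\Gamma_E^<$ cofinal in $\Gamma^<$ are $\omega$-free.
An ungrounded union of grounded $H$-subfields is $\omega$-free.
\end{fact}

For $\omega$-free $K$, the sequences $(\lambda_\rho)$ and $(\omega_\rho)$ define weakly immediate cuts, the \textbf{$\lambda$-cut} and the \textbf{$\omega$-cut}.

\begin{fact}[{\cite[Chapters~10, 14, and~16]{ADH17}, \cite{ADH22}}]\label{fact:adh}\
\begin{enumerate}
\item Every pre-$H$-field has an $H$-closed extension, and $H$-closed fields have the intermediate value property for differential polynomials.
\item\label{adh2} An $H$-field with asymptotic integration has an immediate extension that is closed under integration and embeds into every henselian $H$-field extension closed under integration.
\item\label{adh3} A real closed $\omega$-free $H$-field is newtonian if and only if it has no proper immediate $\mathrm d$-algebraic $H$-field extension.
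\item\label{adh4} Let $K$ be $H$-closed and let $M$ be an $H$-field extension with constant field $C$ and with no element weakly immediate over $K$.
Let $a\in M\setminus K$.
Then $\Psi_{K\langle a\rangle}\setminus\Gamma$ is infinite.
If $y$ realizes the cut of $a$ in any $H$-field extension of $K$, then $a\mapsto y$ gives an $H$-field isomorphism $K\langle a\rangle\to K\langle y\rangle$ over $K$.
\end{enumerate}
\end{fact}

Part~\ref{adh4} is~\cite[Lemma~16.1.2 and Proposition~16.1.5]{ADH17}.

\subsection{Differentially algebraic theories}
Let $T_0$ be a reduct of $T$ that extends the theory of real closed fields, with definable closure $\dcl_0$.

\begin{definition}\label{def:da}
We say that $T$ is \textbf{differentially algebraic over $T_0$} if some $\cR\models T$ has the following property.
For every $\cR$-definable function $F$ and every tuple $u$ independent over $\cR$, the set of all partial derivatives $\der^\alpha F(u)$ has finite $\dcl_0$-rank over $\cR$.
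\end{definition}

In a model of $T_0$ with a $T_0$-derivation, call $y$ \textbf{$\dz$-algebraic} over a differential subfield $E$ if $\{y,y',\ldots\}$ has finite $\dcl_0$-rank over $E$.
Rank counting shows, as usual, that this notion is transitive.

\begin{lemma}\label{lem:da}
Suppose $T$ is differentially algebraic over $T_0$.
Let $M\models T$ carry a $T$-derivation, and let $E$ be a differential subfield over which $M$ has finite rank (for instance, $M=\dcl(E)$).
Then $M$ is $\dz$-algebraic over $E$.
\end{lemma}
\begin{proof}
Amalgamate $M$ and $\cR$ independently over the prime model, and extend the derivation by zero on $\cR$.
Since constants are $\dz$-algebraic, we may thus assume $\cR\subseteq C_E$.
Let $u$ be a basis of $M$ over $E$ and let $b\in M$.
There are a tuple $w$ in $E$, independent over $\cR$, and $\cR$-definable functions $F,X_i$ with $b=F(w,u)$ and $u_i'=X_i(w,u)$.
By the chain rule, every $b^{(k)}$ lies in the ring generated by $E$ and the partial derivatives of $F$ and the $X_i$ at $(w,u)$.
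\end{proof}

\begin{lemma}\label{lem:pfaff}
Let $\cR_0$ be an o-minimal expansion of the real field with analytic cell decomposition.
Let $\cR$ be a reduct of its Pfaffian closure that expands $\cR_0$.
Then $\Th(\cR)$ is differentially algebraic over $\Th(\cR_0)$.
\end{lemma}
\begin{proof}
The type of an independent tuple for a reduct extends to the type of an independent tuple for the full structure.
So we may assume that $\cR$ is the Pfaffian closure.
By Lion and Speissegger~\cite{LS10}, each $\cR$-definable set is a finite union of coordinate projections of nested Rolle leaves.
Such a leaf $V$ is an $\cR$-definable integral manifold of an $\cR_0$-definable distribution.

Apply this to the graph of $F$, and choose a leaf $V$ whose projection contains $(u,F(u))$.
Then $u$ is a regular value of the projection of $V$ to the $u$-coordinates.
So there is a generic point $w$ of $V$ above $(u,F(u))$, and the tangent space $T_wV$ projects onto the $u$-coordinates.
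This space is defined over $D=\dcl_0(\R,w)$.
Hence there are $T$-derivations $\delta_i$ of $\dcl(\R,w)$, zero on $\R$, with $\delta_iu_j=\delta_{ij}$ and with $\delta_iw$ a tuple in $D$.
Now $D$ has finite $\dcl_0$-rank, contains $F(u)$, and is closed under all $\delta_i$.
So it contains all $\der^\alpha F(u)$.
\end{proof}

\section{Cuts in $H_T$-fields}\label{sec:cuts}
Let $u=(u_0,\ldots,u_{n-1})$ be independent over $K$, with $n\geq1$, and let $G\in\dcl(K,u)$.
We write $K_G$ for $\dcl(K,u)$ with the $T$-derivation that extends the derivation of $K$ by $u_i'=u_{i+1}$ for $i<n-1$ and $u_{n-1}'=G$.

\subsection{Convexity}
In this subsection, $T$ is exponential and $K$ is a pre-$H_T$-field.

\begin{lemma}\label{lem:convex}
Let $y_1,y_2$ lie in pre-$H_T$-field extensions $M_1,M_2$ of $K$.
Suppose that both tuples $(y_i,\ldots,y_i^{(n-1)})$ have the type of $u$ over $K$, that $y_1^{(n)}\leq G[y_1]$, and that $y_2^{(n)}\geq G[y_2]$.
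Give $K_G$ the larger of the two valuation rings induced by $M_1$ and $M_2$.
Then $K_G$ is a pre-$H_T$-field extension of $K$.
\end{lemma}
\begin{proof}
Let $F\in K_G$ lie above this valuation ring.
The chain rule gives $F_0,F_1\in K_G$ with $F'=F_0+F_1G$ and
\[
F_0[y_i]+F_1[y_i]\,y_i^{(n)}=F[y_i]'>0\qquad(i=1,2).
\]
Use $i=1$ if $F_1\geq0$, and $i=2$ otherwise, to get $F'>0$.
\end{proof}

\begin{corollary}\label{cor:types}
Let $y_1,y_2$ realize the same cut over $K$ in pre-$H_T$-field extensions, and suppose the sequences $(y_i,y_i',\ldots)$ have different types over $K$.
Then the cut is realized by an element $y$ in a pre-$H_T$-field extension of finite rank.
If $y_1,y_2\succ1$, we can take $y\succ1$.
\end{corollary}
\begin{proof}
Let $n$ be least such that the tuples $(y_i,\ldots,y_i^{(n)})$ have different types.
Their first $n$ entries are independent, since differentiating a first dependence would determine all higher derivatives.
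So $y_1^{(n)}$ and $y_2^{(n)}$ have different order types over $\dcl(K,u)$.
After swapping $y_1$ and $y_2$ if necessary, Lemma~\ref{lem:convex} applies to some $G$.
\end{proof}

\subsection{Boxes}
For the rest of this section, $T$ is arbitrary and $K$ is an $H_T$-field with asymptotic integration.
Let $q$ be a weakly immediate cut over $K$ with realization $a$, and put $S=v(a-K)$.

A \textbf{frame} is a triple $\sigma=(b,\fm,\phi)$ in $K$ with $\fm>0$, $a-b\prec\fm$, and $\phi$ active.
Let $z_i^\sigma$ be the affine function of $Y_0,\ldots,Y_i$ given by
\[
z_i^\sigma[y]=(\phi^{-1}\der)^i\big((y-b)/\fm\big).
\]
Its coefficient of $Y_i$ is $1/r_i^\sigma$, where $r_i^\sigma=\fm\phi^i$.
A frame $\tau$ is \textbf{finer} than $\sigma$ if $\fm_\tau\prec\fm_\sigma$ and $\phi_\tau\preceq\phi_\sigma$.
Since $\phi_\sigma^{-1}\der$ is small, the Leibniz rule then gives
\begin{equation}\label{eq:finer}
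z_i^\sigma\in\fo+\fo z_0^\tau+\cdots+\fo z_i^\tau.
\end{equation}
The frames form a directed set, and \emph{eventually} means for all sufficiently fine frames.
The \textbf{box} of $\sigma$ in $K^n$ is given by $|z_i^\sigma|<1$ for $i<n$.
Let $\pi_n$ be the partial type consisting of all these boxes.
Then $\pi_1$ is equivalent to $q$.
If $y$ realizes $q$ in a pre-$H$-field extension, then $(y,\ldots,y^{(n-1)})$ realizes $\pi_n$, again by smallness.

The \textbf{order} of $q$ is the least $n$ such that $\pi_{n+1}$ does not generate a complete type, or $\infty$ if there is none.
It is invariant under compositional conjugation, and passing to a reduct of $T$ cannot decrease it.

\begin{lemma}\label{lem:box}\
\begin{enumerate}
\item\label{box1} If $y$ realizes $q$ in a pre-$H_T$-field extension and $y,\ldots,y^{(n)}$ are dependent over $K$, then $q$ has order at most $n$.
\item\label{box2} If $\pi_n$ is complete and $u\models\pi_n$, then each $u_k$ is weakly immediate over $\dcl(K,u_0,\ldots,u_{k-1})$.
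\item\label{box3} If $q$ has order $n$ and $u\models\pi_n$, then $(u,G)\models\pi_{n+1}$ for some $G\in\dcl(K,u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Boxes are open, so a complete $\pi_n$ is the type of an independent tuple.
This gives~\ref{box1}.
Now let $\pi_k$ be complete and $u\models\pi_k$.
By~\eqref{eq:finer}, the conditions $|z_k^\sigma(u,Y)|<1$ are equivalent to a nest of valuation balls in $\dcl(K,u)$.
If the nest has a point in $\dcl(K,u)$, then $\pi_{k+1}$ has a dependent realization and is incomplete.
Otherwise the nest defines a weakly immediate cut, and $\pi_{k+1}$ is complete.
This gives~\ref{box2} and~\ref{box3}.
\end{proof}

\subsection{Round cuts}\label{subsec:round}
Fix $t>\cO$, and conjugate compositionally so that $t^\dagger=1$.
The derivation is then small.
For $f\neq0$ in a real closed $H$-field extension, put
\[
d(f)=\max(t,|f^\dagger|).
\]
Let $r>0$ be rational.
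Differentiating $|f|^{\mp r}$ gives $f^\dagger\prec|f|^r$ for $f\succeq1$, and $f^\dagger\prec|f|^{-r}$ for $f\preceq1$.
The first inequality gives $d(f\,d(f)^k)\asymp d(f)$ for $k\in\Z$.
The second, applied to $\epsilon/\fm$, gives the first half of the following, and the second half follows by induction on $k\in\N$:
\begin{equation}\label{eq:jets}
0\neq\epsilon\preceq\fm\quad\Longrightarrow\quad\epsilon\,d(\epsilon)^k\preceq\fm\,d(\fm)^k\ \text{ and }\ \epsilon^{(k)}\preceq\fm\,d(\fm)^k.
\end{equation}

\begin{definition}
The cut $q$ is \textbf{round} if, for some choice of $t$, we have $v(\fm/d(\fm))\in S$ whenever $v\fm\in S$.
\end{definition}

Let $q$ be round.
Then $v(\fm\,d(\fm)^{-k})\in S$ for all $k$ whenever $v\fm\in S$.
Take $a$ in an elementary extension of $K$.
A \textbf{cube} is a set $\{Y:|Y_i-c_i|<\fm\text{ for }i\leq n\}$ with $c_i,\fm\in K$, $v\fm\in S$, and $a^{(i)}-c_i\prec\fm$.
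\emph{The cubes and the boxes in $K^{n+1}$ generate the same filter.}
To see this, put $d=d(\fm)$.
By~\eqref{eq:jets}, the box of $(b,\fm,1)$ has diameter $\preceq\fm d^n$.
Conversely, an active $\phi$ satisfies $\phi^{-1}\prec t$, so the linear coefficients of $z_0^\sigma,\ldots,z_n^\sigma$ are $\preceq d^{2n}/\fm$.
Hence the box of $\sigma$ contains a cube of radius $\fm d^{-2n-1}$.

\section{Cuts of finite order in the power bounded case}\label{sec:pb}
In this section, $T$ is power bounded and $K$ is an $\omega$-free $H_T$-field.
Let $q$ be a weakly immediate cut of finite order $n$, and take $u$ and $G$ as in Lemma~\ref{lem:box}\ref{box3}.
Put $L=K_G$, $a=u_0$, and $S=v(a-K)$.
By Fact~\ref{fact:val}\ref{val2}, $L$ is an immediate valued field extension of $K$.

\subsection{Cauchy estimates}

\begin{lemma}\label{lem:cauchy}
If $F\in\cO_L$, then eventually $\der F/\der z_i^\sigma\prec1$ for all $i<n$.
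\end{lemma}
\begin{proof}
By downward induction on $k$, suppose that $\sigma$ works for all $i>k$.
Put $\Phi=\der F/\der z_k^\sigma$.
For finer $\tau$, \eqref{eq:finer} gives
\[
\der F/\der z_k^\tau=e\,\Phi+\sum_{i>k}e_i\,\der F/\der z_i^\sigma\qquad(e,e_i\in\fo).
\]
If $\Phi\neq0$, take $\kappa\in K$ with $\Phi\sim\kappa$, and take $c\in\cO$ with $|F|<c$.
As $\pi_n$ is complete, we can choose $\tau$ such that on its whole box, $F$ is $C^1$, $|F|<c$, $\frac12<\Phi/\kappa<2$, and $|\der F/\der z_i^\sigma|<1$ for $i>k$.
The mean value theorem on the $z_k^\tau$-axis gives $e\kappa\preceq1$.
So $\der F/\der z_i^\tau\preceq1$ for all $i\geq k$, and this is also true if $\Phi=0$.
By~\eqref{eq:finer}, these inequalities are strict for all frames finer than $\tau$.
\end{proof}

\begin{lemma}\label{lem:imm}
$L$ is an immediate $H_T$-field extension of $K$.
The cut of every element of $L\setminus K$ is weakly immediate of order at most $n$.
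\end{lemma}
\begin{proof}
Let $y$ realize $q$ in an elementary extension, and identify $u$ with $(y,\ldots,y^{(n-1)})$.
For $F\prec1$ in $L$, we eventually have
\[
F'-F[y]'=(G-y^{(n)})\,\der F/\der Y_{n-1}\prec r_n^\sigma/r_{n-1}^\sigma=\phi.
\]
Also $F[y]'\prec\phi$, so $F'\prec\phi$ for all active $\phi$.
An element above $\cO_L$ has the form $f(1+F)$ with $f\in K^{>\cO}$ and $F\prec1$, so its logarithmic derivative is $\sim f^\dagger>0$.
This proves the first claim, and the second follows from Lemma~\ref{lem:box}\ref{box1}.
\end{proof}

Let $A=\der^n+a_1\der^{n-1}+\cdots+a_n\in L[\der]$ be the linearization of $P=Y_n-G$, so $a_{n-i}=\der P/\der Y_i$.
For a frame $\sigma=(b,\fm,\phi)$ and $\delta=\phi^{-1}\der$, write
\[
A(\fm z)=r_n^\sigma(\delta^n+b_1\delta^{n-1}+\cdots+b_n)z,
\]
so $r_n^\sigma b_{n-i}=\der P/\der z_i^\sigma$.
For any fixed frame $\rho$, we have $P=r_n^\rho(z_n^\rho-F)$ with $F=z_n^\rho(u,G)\in\cO_L$.
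So Lemma~\ref{lem:cauchy} and~\eqref{eq:finer} give
\begin{equation}\label{eq:b}
b_1,\ldots,b_n\preceq r_n^\rho/r_n^\sigma\quad\text{for all sufficiently fine }\sigma.
\end{equation}
We also need two classical transformation rules; see~\cite{Wil06}.
They follow by expanding $\phi^k\delta^k=(\der-(k-1)\phi^\dagger)\cdots(\der-\phi^\dagger)\der$, and the second requires $n\geq2$:
\begin{gather}
a_1+n\fm^\dagger+\tbinom n2\phi^\dagger=\phi b_1,\label{eq:trace}\\
a_2-\tfrac{n-1}{2n}a_1^2-\tfrac{n-1}2a_1'-\tfrac{n^3-n}{24}\,\omega(-\phi^\dagger)=\phi^2\big(b_2-\tfrac{n-1}{2n}b_1^2\big)-\tfrac{n-1}2\phi b_1'.\label{eq:wil}
\end{gather}

\subsection{Jammed cuts}
Call $q$ \textbf{jammed} if for every $\alpha\in\Gamma^>$ there is $\gamma\in S$ with $\gamma+\alpha\notin S$.
Suppose $q$ is jammed, and let $\phi_0$ be active.
Take $w\succ1$ in $K^>$ such that $w'\prec\phi_0$ and $\phi_0/w$ is active.
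By Fact~\ref{fact:omega}, some frame $\rho$ satisfies $r_n^\rho/r_n^\sigma\prec w$ for all $\sigma$.
So eventually all $b_i\prec w$, and hence $b_1'\prec w'$.
Therefore:
\begin{equation}\label{eq:jam}
\text{eventually, the right side of~\eqref{eq:trace} is $\prec\phi_0$ and that of~\eqref{eq:wil} is $\prec\phi_0^2$.}
\end{equation}

\begin{proposition}\label{prop:lambda}
The $\lambda$-cut and the $\omega$-cut have infinite order, and so does every weakly immediate cut with $S=\Psi^\downarrow$.
\end{proposition}
\begin{proof}
Suppose $q$ has finite order $n$ and $S=k\Psi^\downarrow$ with $k\in\{1,2\}$.
Then $q$ is jammed, and the frames with $\fm=\gamma_\rho^k$ and $\phi=\gamma_\rho$ are cofinal.
By~\eqref{eq:trace} and~\eqref{eq:jam}, the element $a_1/(nk+\binom n2)$ of $L$ realizes the $\lambda$-cut.
So the $\lambda$-cut has order at most $n$.
The $\omega$-cut has $k=2$, so it remains to treat the $\lambda$-cut.

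Suppose that $q$ is the $\lambda$-cut and has order $n$.
Then $\omega(a)\in L$ realizes the $\omega$-cut.
By Lemma~\ref{lem:imm} and the previous paragraph, the $\omega$-cut has order exactly $n$.
So $w=(\omega(a),\ldots,\omega(a)^{(n-1)})$ is a second basis of $L$, and Lemma~\ref{lem:cauchy} applies to both bases.
Put $J=\det(\der w/\der u)\in L^\times$ and $N=\binom n2$.
Given active $\phi$, apply that lemma to the coordinates of $w$ in a frame $(\,\cdot\,,\phi^2,\phi)$, as functions of $u$.
Apply it also to the coordinates of $u$ in a frame $(\,\cdot\,,\phi,\phi)$, as functions of $w$.
Taking determinants, we get an active $\phi_1$ with
\[
J\phi_1^{n+N}\prec\phi^{2n+N},\qquad J^{-1}\phi_1^{2n+N}\prec\phi^{n+N}.
\]
If $\alpha>0$ and $v\phi+\alpha>\Psi$, it follows that $|vJ-n\,v\phi|<(2n+N)\alpha$.
So $vJ/n\in\Gamma$ is the supremum of $\Psi$, contradicting Fact~\ref{fact:omega}.
\end{proof}

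\begin{corollary}\label{cor:ofree}
Let $M$ be an $H_T$-field extension of $K$ in which each set $\{y,y',\ldots\}$ has finite rank over $K$.
Then $\Gamma^<$ is cofinal in $\Gamma_M^<$, and $M$ is $\omega$-free.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:box}\ref{box1}, $M$ realizes neither the $\lambda$-cut nor the $\omega$-cut.
Cofinality follows from Fact~\ref{fact:omega}\ref{om2}, and each $f\in M$ satisfies $f-\omega_\rho\succeq\gamma_\rho^2$ for large $\rho$.
\end{proof}

\begin{lemma}\label{lem:jam}
If $K$ is Liouville closed, then a cut $q$ of finite order is not jammed.
\end{lemma}
\begin{proof}
Suppose $q$ is jammed.
If $n\geq2$, then~\eqref{eq:wil} and~\eqref{eq:jam} with $\phi=\gamma_\rho$ show that $L$ realizes the $\omega$-cut.
This contradicts Proposition~\ref{prop:lambda}, so $n=1$.
By the same proposition, if $h\in L$ can be approximated from $K$ to within every active element, then $v(h-g)>\Psi$ for some $g\in K$.
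This applies to $a_1$ by~\eqref{eq:trace}, so there is $\fm_0\in K^>$ with $v(a_1+\fm_0^\dagger)>\Psi$.
For every active $\phi_0$ we then eventually have $(\fm/\fm_0)^\dagger\prec\phi_0$.
Hence $v\fm$ converges to $v\fm_0$, and $h=a/\fm_0$ satisfies $v(h-K)=\Gamma^<$.
So $h'$ can be approximated to within every active element, and $v(h'-f')>\Psi$ for some $f\in K$.
This gives $h-f\preceq1$, a contradiction.
\end{proof}

\subsection{Reduction to round cuts}

\begin{proposition}\label{prop:reduce}
If $K$ is Liouville closed and has a weakly immediate cut of finite order, then it has a round cut of finite order.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:jam}, there is $t>\cO$ with $S+vt=S$.
Arrange $t^\dagger=1$.
For $\fm>0$ with $v\fm\in S$, put
\[
I_\fm=\{f\in L:f\preceq\fm/\fn\text{ for some $\fn\in K$ with }v\fn\in S\}.
\]
This $\cO_L$-module is closed under multiplication by $t$.
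Put $h=-a_1/n$.
Apply~\eqref{eq:b} with $\rho=(\,\cdot\,,\fm,1)$ and a sufficiently fine $\sigma=(\,\cdot\,,\fn,\phi)$.
Since $t^{-1}\prec\phi\preceq1$, we have $\phi^\dagger\preceq1$, and~\eqref{eq:trace} gives $h-\fn^\dagger\preceq t^n\fm/\fn$.
Also $(\fm/\fn)^\dagger\preceq\fm/\fn$.
Thus $h-\fm^\dagger\in I_\fm$ for all $\fm$.

Suppose some $g\in K$ satisfies $h-g\in I_\fm$ for all $\fm$.
Write $g=\fm_0^\dagger$ with $\fm_0>0$.
Then $d(\fm/\fm_0)\in I_\fm$ for all $\fm$, so the cut of $a/\fm_0$ is round.

Now suppose there is no such $g$, so $h\notin K$.
Given $g\in K$, choose $\fm$ with $h-g\notin I_\fm$, and then $\fn$ with $h-\fm^\dagger\notin I_\fn$.
Then $h-g\succ t^2$ and $\fn\prec\fm$, and
\[
h-\fm^\dagger\sim(\fn/\fm)^\dagger\preceq(\fm/\fn)^{1/2}\prec|h-g|^{1/2}.
\]
So each $f\in K^>$ with $vf\in v(h-K)$ satisfies $f\succ t^2$ and $vf/2\in v(h-K)$.
For such $f$ we have $d(f)\preceq f^{1/2}$, so the cut of $h$ is round.
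In both cases the order is finite by Lemma~\ref{lem:imm}.
\end{proof}

\section{Realizing round cuts}\label{sec:round}
In this section $T$ is arbitrary.
Consider the following first-order scheme on an $H_T$-field $M$.
\begin{itemize}
\item[(N)] Let $t>\cO_M$ and $\delta=\der/t^\dagger$.
Let $P\colon(-1,1)^{n+1}\to M$ be a definable $C^2$-function whose second partial derivatives are bounded by $1$, with $\max_i|\der_iP(0)|\asymp1$ and $P(0)\preceq t^{-20(n+1)}$.
Then $P(y,\delta y,\ldots,\delta^ny)=0$ for some $y\prec1$.
\end{itemize}
Below we arrange $t^\dagger=1$.
For a linear differential operator $A\neq0$ of order at most $n$, let $\|A\|$ be the largest absolute value of its coefficients, and let $A_{\times\fm}$ be the operator $z\mapsto A(\fm z)$.
Applying~\eqref{eq:jets} to $1/\fm$ gives $\|A_{\times\fm}\|\succeq\|A\|\,\fm\,d(\fm)^{-n}$.

\begin{lemma}\label{lem:linear}
For all but finitely many rational $s$, we have $A(\fm t^{-s})\asymp\|A_{\times\fm}\|t^{-s}$.
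In an $H$-closed field, if $f\preceq\|A_{\times\fm}\|t^{-r}$ for some rational $r>0$, then $A(\epsilon)=f$ for some $\epsilon\prec\fm$.
In particular, this holds if $\|A\|\asymp1$ and $f\preceq\fm\,d(\fm)^{-n-1}$.
\end{lemma}
\begin{proof}
If $A_{\times\fm}=\sum c_i\der^i$, then $A(\fm t^{-s})=t^{-s}\sum c_i(-s)^i$, which gives the first claim.
For the second, choose such an $s$ in $(0,r)$ and use the intermediate value property between $\pm\fm t^{-s}$.
\end{proof}

\begin{proposition}\label{prop:round}
Let $K$ be an $H_T$-field with asymptotic integration, let $q$ be a round cut of finite order $n$, and take $G$ as in Lemma~\ref{lem:box}\ref{box3}.
\begin{enumerate}
\item\label{r1} The function $y^{(n)}-G[y]$ takes both signs on every interval of $K$ around $q$.
\item\label{r2} There is a ball $B$ around $q$ in which $y^{(n)}=G[y]$ has at most $|C|$ solutions, in any $H_T$-field extension with constant field $C$.
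\item\label{r3} In every $H$-closed $H_T$-field extension satisfying \textup{(N)}, some solution realizes $q$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a better equation.}
Put $P_0=Y_n-G$.
Its zero set $Z$ meets every cube.
Since $\pi_n$ is complete, there are a cube $D_0$ and an index $k$ such that on $D_0$, the function $P_0$ is $C^3$ and $|\der_kP_0|\geq|\der_iP_0|$ for all $i$.
Let $\Pi$ be the projection that omits $Y_k$, and let $D$ be any cube whose radius is $\prec$ that of $D_0$.
By the mean value theorem, each line in direction $k$ through $D$ meets $Z\cap D_0$ exactly once, at a distance from $D$ that is $\preceq$ the radius of $D$.
So over $\Pi D$, the set $Z\cap D_0$ is the graph of a $C^3$-function $G_1$ with $|\der_iG_1|\leq1$.
For small enough $D$, this graph lies in any given cube.

The sets $\Pi D$ generate a complete type.
Indeed, a definable condition on $\Pi Y$ with $Y\in Z$ is a condition on $(Y_0,\ldots,Y_{n-1})$, so it is decided on some cube.
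Hence the third partial derivatives of $G_1$ have constant sign on some $\Pi D$.
There each $\der_iG_1$ is bounded by $1$, and is convex or concave along each coordinate line.
On a smaller cube, its partial derivatives are therefore bounded by $4$ divided by the radius of $D$.

Put $P=Y_k-G_1$.
We have found $\fm_0>0$ with $v\fm_0\in S$, and a cube on which $P$ has the sign of $P_0$ or of $-P_0$ throughout, $\max_i|\der_iP|=1$, and $|\der_i\der_jP|\leq1/\fm_0$.

\emph{Step 2: linearization.}
Choose a frame $(b_1,\fm_1,1)$ whose box lies in this cube, with $\fm_1d(\fm_1)^{3n+1}\prec\fm_0$.
Let $B$ be the ball $y-b_1\prec\fm_1$.
For $y\in B$ put $A_y=\sum_i(\der_iP)[y]\,\der^i$, so $\|A_y\|=1$.
For distinct $y,y+\epsilon\in B$ in any $H_T$-field extension, Taylor's formula and~\eqref{eq:jets} give
\begin{equation}\label{eq:taylor}
P[y+\epsilon]-P[y]-A_y(\epsilon)\preceq\epsilon\,d(\epsilon)^{-n-1},\qquad\|A_{y+\epsilon}-A_y\|\preceq d(\epsilon)^{-2n-1}.
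\end{equation}
Suppose $y$ and $y+\epsilon$ are both solutions.
By Lemma~\ref{lem:linear}, $A_y$ has a zero $\sim\epsilon$ in an $H$-closed extension.
Zeros of different valuation are linearly independent over the constants.
So:
\begin{equation}\label{eq:few}
\text{the distances from one solution in $B$ to the others have at most $n$ valuations.}
\end{equation}
A set with this property has at most $|C|$ elements if the residue field is $C$.
Indeed, the smallest closed ball containing it splits into at most $|C|$ open balls, and within each of these the property holds with $n-1$.
This proves~\ref{r2}.

\emph{Step 3: solutions near the cut.}
Let $0<\fm\prec\fm_1$ with $v\fm\in S$, and put $d=d(\fm)$.
Since $Z$ meets all cubes and $q$ is round, there is $b\in K$ with $a-b\prec\fm$ and $P[b]\preceq\fm d^{-21(n+1)}$.
For suitable rational $s\in(0,1)$, Lemma~\ref{lem:linear} and~\eqref{eq:taylor} give $P[b\pm\fm t^{-s}]\sim\pm A_b(\fm t^{-s})$.
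This proves~\ref{r1}.

Now let $M$ be as in~\ref{r3}.
View $P[b+\fm z]/\|(A_b)_{\times\fm}\|$ as a function of $z,\ldots,z^{(n)}$.
Its second partial derivatives are $\preceq\fm d^{3n}/\fm_0\prec1$, and it satisfies the other hypotheses of (N) by the choice of $b$.
So $M$ has a solution in every $K$-ball around $q$.
If none realized $q$, we could choose $n+2$ solutions, each in a $K$-ball around $q$ that omits the earlier ones and contains the later ones.
This contradicts~\eqref{eq:few}.
\end{proof}

\section{Extensions of $H_T$-fields}\label{sec:ext}
\emph{In this section and the next, $T$ is exponential and differentially algebraic over a power bounded reduct $T_0$.}
By Corollary~\ref{cor:ofree} for $T_0$, every $\dz$-algebraic $H_T$-field extension of an $\omega$-free $H_T$-field is $\omega$-free.
By Lemma~\ref{lem:da}, this includes the extensions of finite rank.

\subsection{Closed $H_T$-fields}
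An $H_T$-field is \textbf{closed} if it is $\omega$-free and newtonian and its $T_0$-reduct satisfies (N).
It is then closed under integration and $\exp$, so it is $H$-closed.
A cut over $K$ is \textbf{free} if it is not realized in any $\dz$-algebraic pre-$H_{T_0}$-field extension of $K$.
By Corollary~\ref{cor:types} and Lemma~\ref{lem:da}:
\begin{equation}\label{eq:free}
\text{if $y$ realizes a free cut, then this cut determines the type of $(y,y',\ldots)$ over $K$.}
\end{equation}

\begin{proposition}\label{prop:closed}
For an $\omega$-free $H_T$-field $K$, the following are equivalent:
\begin{enumerate}
\item\label{c1} $K$ is closed;
\item\label{c2} every weakly immediate cut over $K$ has infinite order for $T_0$;
\item\label{c3} $K$ is closed and satisfies \textup{(N)} for all $\cL$-definable functions.
\end{enumerate}
If $T_0$ is the theory of real closed fields, these conditions hold whenever $K$ is newtonian.
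\end{proposition}
\begin{proof}
If $K$ is closed and~\ref{c2} fails, then Proposition~\ref{prop:reduce} gives a round cut of finite order for $T_0$.
By Proposition~\ref{prop:round}\ref{r3} for $T_0$, this cut is realized in $K$, which is absurd.
So~\ref{c1} implies~\ref{c2}.
The last claim follows from Lemma~\ref{lem:imm} and Fact~\ref{fact:adh}\ref{adh3}.

Assume~\ref{c2}.
All weakly immediate cuts are free by Lemma~\ref{lem:box}\ref{box1}, so $K$ is newtonian and hence $H$-closed.
Suppose that an $\cL$-definable $P$ violates (N), where $t^\dagger=1$.
Define $A_y$ as before.
Let $y\prec1$ with $f=|P[y]|\preceq t^{-20(n+1)}$, and let $B_y$ be the ball $\{w:w-y\prec f^{3/4}\}$.
We have $d(f^{3/4})^{n+1}\preceq f^{-1/20}$, so Lemma~\ref{lem:linear} gives $\epsilon\prec f^{3/4}$ with $A_y(\epsilon)=-P[y]$.
By Taylor's formula and~\eqref{eq:jets},
\[
P[y+\epsilon]\preceq f^{7/5},\qquad P[y+2\epsilon]\sim-P[y],\qquad P[w]\preceq f^{7/10}\ \text{ for }w\in B_y.
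\]
Start with $y_0=0$, and pass from $y_\rho=y$ to $y_{\rho+1}=y+\epsilon$.
At a limit stage, choose a point $w$ in all earlier balls $B_{y_\rho}$, if there is one.
Using $w\in B_{y_{\rho+3}}$, we get $P[w]\preceq|P[y_\rho]|^{7/5}$ for all earlier $\rho$, so the balls keep shrinking.
The process must stop, and it can only stop at a nest with empty intersection.
This nest defines a weakly immediate cut, and $P$ takes both signs in each of its balls.
By compactness, $P$ takes both signs on realizations of the cut in an elementary extension.
This contradicts~\eqref{eq:free}.
\end{proof}

\begin{lemma}\label{lem:step}
Let $K$ be $\omega$-free and not closed.
Then $K$ has a proper $H_T$-field extension $\dcl(K\langle y\rangle)$ of finite rank, with constant field $C$, that embeds over $K$ into every closed extension.
Moreover, $y$ satisfies a quantifier-free formula over $K$ that has at most $|C|$ solutions in any $H_T$-field extension with constant field $C$.
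\end{lemma}
\begin{proof}
Suppose some $s\in K$ has no integral in $K$.
Fact~\ref{fact:adh}\ref{adh2} gives an integral $a$ whose cut $q$ is weakly immediate, such that each closed extension contains an integral of $s$ realizing $q$.
If $a-b\prec\fm\not\asymp1$, then $(b\pm\fm)'-s\sim\pm\fm'$.
So the three conclusions of Proposition~\ref{prop:round} hold with $n=1$ and $G=s$.
Otherwise $K$ is Liouville closed.
Propositions~\ref{prop:closed} and~\ref{prop:reduce} then give a round cut $q$ of finite order for $T_0$, hence for $T$, and Proposition~\ref{prop:round} applies to $q$ and $T$.

In both cases, the sign change and compactness provide $y_1,y_2$ as in Lemma~\ref{lem:convex}.
So $K_G$ is a pre-$H_T$-field.
By Lemma~\ref{lem:box}\ref{box2} and Fact~\ref{fact:val}\ref{val2}, its valuation ring is unique and its residue field is $C$.
Hence $K_G$ is an $H_T$-field with constant field $C$.
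Any solution of $y^{(n)}=G[y]$ that realizes $q$ generates a copy of $K_G$.
Closed extensions contain such a solution, as they satisfy (N) for $T$ by Proposition~\ref{prop:closed}.
\end{proof}

\begin{corollary}\label{cor:closure}
Every $\omega$-free $H_T$-field $K$ has a closed $\dz$-algebraic extension with constant field $C$.
\end{corollary}
\begin{proof}
Iterate Lemma~\ref{lem:step}, taking unions at limit stages.
Inside any stage, close $K$ under $\dcl$, under $\der$, and under adding quantifier-free definable sets of size at most $|C|$.
The result has size at most $|K|+|\cL|$, and by induction it is the whole stage.
So the process terminates.
\end{proof}

\begin{lemma}\label{lem:freecut}
Let $K$ be closed, and let $M$ be a proper $H_T$-field extension with constant field $C$.
Then some $a\in M$ realizes a free cut over $K$.
\end{lemma}
\begin{proof}
A weakly immediate element will do, by Proposition~\ref{prop:closed}.
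If there is none, take any $a\in M\setminus K$, and let $y$ realize its cut in a pre-$H_{T_0}$-field extension.
By Fact~\ref{fact:adh}\ref{adh4}, the value group of $K\langle y\rangle$ has infinitely many elements with distinct $\psi$-values outside $\Gamma$.
These elements are $\Lambda$-linearly independent over $\Gamma$, where $\Lambda$ is the field of exponents of $T_0$.
By Fact~\ref{fact:val}\ref{val3}, $y$ is not $\dz$-algebraic over $K$.
\end{proof}

\begin{corollary}\label{cor:algembed}
Let $K$ be $\omega$-free, and let $F$ be a $\dz$-algebraic $H_T$-field extension with constant field $C$.
Then $F$ embeds over $K$ into every closed extension $M$ of $K$.
\end{corollary}
\begin{proof}
By Corollary~\ref{cor:closure}, we may assume that $F$ is closed.
The domain of a maximal partial embedding of $F$ into $M$ over $K$ is closed by Lemma~\ref{lem:step}.
It equals $F$ by Lemma~\ref{lem:freecut}.
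\end{proof}

\subsection{Constructing $\omega$-free extensions}

\begin{lemma}\label{lem:gap}
If an $H_T$-field $K$ is not $\omega$-free, then it has an $H_T$-field extension with a gap.
\end{lemma}
\begin{proof}
Since $K$ is ungrounded, we may assume that it has asymptotic integration.
The elements $y_\rho^+=\log\gamma_\rho$ and $y_\rho^-=\log(\gamma_\rho/\ell_\rho)$ approach a weakly immediate cut $q$ with $S=\Gamma^<$ from its two sides.
If $y$ realizes $q$, then $\Psi<v(e^y)<(\Gamma^>)'$.
So it suffices to realize $q$ in an $H_T$-field obtained by finitely many weakly immediate extensions, since $\Gamma^<$ stays cofinal there by Fact~\ref{fact:val}\ref{val2}.

Suppose $\lambda_\rho\leadsto\lambda\in K$.
Then $y'+\lambda$ is positive at $y_\rho^+$ and negative at $y_\rho^-$, and we use Lemma~\ref{lem:convex} with $n=1$.

Otherwise, take a pseudolimit $f\in K$ of $(\omega_\rho)$.
Since $\omega(\lambda_\rho+\gamma_\rho)=\omega_\rho-\gamma_\rho^2$, the expression $2y''-(y')^2+e^{2y}-f$ is $\sim\pm\gamma_\rho^2$ at $y_\rho^\pm$.
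If $y$ realizes $q$ in an $H$-field extension, then $\lambda_\rho\leadsto-y'$.
So Lemma~\ref{lem:convex} with $n=2$ finishes the proof, once we show that $(\lambda_\rho)$ has no pseudolimit $F(y)\in\dcl(K,y)$.

Suppose it has one, so $v(F(y)-K)=\Psi^\downarrow$.
Write $F_1,F_2$ for the first two derivatives of the function $F$.
If $|F_2/F_1|\leq1/w$ near $q$ for some $w\in K^{>\cO}$, then $F_1$ has constant valuation near $q$.
By the mean value theorem, $\Psi^\downarrow$ is then a translate of $\Gamma^<$, which is false.
So by Fact~\ref{fact:val}\ref{val2}, there is $c\in C$ with $|F_1|\leq c|F_2|$ near $q$.
For $b\in K$ near $q$, on the side where $|F_1|$ is smaller, this gives $|F(y)-F(b)|\leq c|F_1(y)|$.
For a suitable sign we also have $|F_1(y)|\leq|F(y\pm1)-F(y)|$.
The last term has valuation $>\Psi$, because $y\pm1$ realizes $q$.
Hence $v(F(y)-F(b))>\Psi$, a contradiction.
\end{proof}

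\begin{proposition}\label{prop:ofreeext}
Every $H_T$-field has an $\omega$-free $H_T$-field extension.
\end{proposition}
\begin{proof}
First let $K$ have a gap.
After compositional conjugation, the gap is $0$.
Let $L=\dcl(K,\ell)$ with $\cO<\ell<K^{>\cO}$ and $\ell'=1$, and put $\dot\cO=\{f\in L:|f|<K^{>\cO}\}$.
Then $(L,\dot\cO)$ is a pre-$H_T$-field.
This is trivial if $K=C$.
Otherwise, apply Lemma~\ref{lem:convex} to a constant realization and an infinite realization of the cut of $\ell$ in an elementary extension of $K$.

By Fact~\ref{fact:val}\ref{val1}, each $F\in\dot\cO$ has the form $h+\epsilon$, with $h\in\dcl(C,\ell)$ and $|\epsilon|\leq\eta$ for some $\eta\in\fo$.
Then $|\epsilon'|\leq|\eta'|\in\fo$.
If $F>C$, then $h'$ is a positive element of $\dcl(C,\ell)$, so $F'>0$.
If $|F|$ is bounded by a constant, then $h$ has a limit in $C$.
Hence $L$, with the convex hull of $C$, is an $H_T$-field.
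For every $f\in K$ we have
\[
f-\omega(-\ell^{\dagger\dagger})=f-\ell^{-2}\succeq(\ell^\dagger)^2.
\]
Now alternate this construction with Lemma~\ref{lem:gap}.
Either some stage is $\omega$-free, or the union is.
\end{proof}

\subsection{The cut above the constants}

\begin{lemma}\label{lem:ell}
Let $E$ be closed, and let $\ell,\ell^*>0$ lie in $H_T$-field extensions $K,L$ of $E$, with $\Gamma_E^<<v\ell,v\ell^*<0$.
Suppose $C_K=C_E$.
Then $\dcl(E\langle\ell\rangle)$ is $\omega$-free, and $\ell\mapsto\ell^*$ defines an embedding of it into $L$ over $E$.
\end{lemma}
\begin{proof}
The element $\lambda=-(\ell')^\dagger$ realizes the $\lambda$-cut.
So $\dcl_0(E\langle\lambda\rangle)$ is an immediate extension of $E$, by Proposition~\ref{prop:lambda} and Lemma~\ref{lem:box}\ref{box2}.
Consider the differential fields
\[
E_k=\dcl_0\big(E\langle\lambda\rangle,\ell',\ell,\log\ell,\ldots,\log_k\ell\big).
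\]
As $\Psi_E$ has no supremum, $\Gamma_E^>$ is coinitial in the positive part of $\Gamma_E\oplus\Lambda v\ell'$.
By Fact~\ref{fact:val}\ref{val3}, the value group of $E_k$ is therefore $\Gamma_E\oplus\Lambda v\ell'\oplus\bigoplus_{i\leq k}\Lambda v(\log_i\ell)$.
So each $E_k$ is grounded, and their union is $\omega$-free.
By Lemma~\ref{lem:da} and Corollary~\ref{cor:ofree}, $\dcl(E\langle\ell\rangle)$ is $\omega$-free, and the $\log_k\ell$ are coinitial among its positive infinite elements.

The sequences of derivatives of $\ell$ and $\ell^*$ have the same type over $E$.
Otherwise Corollary~\ref{cor:types} and Fact~\ref{fact:omega}\ref{om2} would give a realization of the free $\lambda$-cut in an extension of finite rank.
The resulting embedding preserves the valuation, since all $\log_k\ell^*$ are infinite.
\end{proof}

\section{A model complete theory of $H_T$-fields}\label{sec:mc}

\begin{proposition}\label{prop:embed}
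Let $K$ and $L$ be closed $H_T$-fields, where $L$ is $|K|^+$-saturated.
Every embedding into $L$ of an $\omega$-free $H_T$-subfield of $K$ extends to $K$.
\end{proposition}
\begin{proof}
Take a maximal extension of the embedding to an $\omega$-free $H_T$-subfield $E$, and identify $E$ with its image.

Suppose $c\in C_K\setminus C_E$.
Choose $c^*\in C_L$ with the same cut over $C_E$, and hence over $E$.
The isomorphism $\dcl(E,c)\to\dcl(E,c^*)$ commutes with the derivations.
By Fact~\ref{fact:val}\ref{val1}, both sides are $H_T$-fields, with constant fields $\dcl(C_E,c)$ and $\dcl(C_E,c^*)$.
So the isomorphism also preserves the valuations.
Its domain is $\omega$-free, contradicting maximality.
Thus $C_E=C_K$.

By Lemma~\ref{lem:step}, $E$ is closed.
By Lemma~\ref{lem:ell} and saturation, $\Gamma_E^<$ is cofinal in $\Gamma_K^<$.
Suppose $E\neq K$.
Lemma~\ref{lem:freecut} gives $a\in K$ with a free cut over $E$, and we realize this cut by $a^*\in L$.
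By~\eqref{eq:free}, $a\mapsto a^*$ defines a differential $\cL$-embedding of $\dcl(E\langle a\rangle)$.
Each bounded element of $K$ is bounded by an element of $C_E$, and each positive infinite element of $K$ exceeds one of $E$.
So this embedding preserves the valuation.
Its domain is $\omega$-free by Fact~\ref{fact:omega}, again contradicting maximality.
\end{proof}

\begin{theorem}\label{thm:main}
The theory of closed $H_T$-fields is the model companion of the theory of $H_T$-fields, and the model completion of the theory of $\omega$-free $H_T$-fields.
Its two completions are obtained by specifying whether the derivation is small.
\end{theorem}
\begin{proof}
Every $H_T$-field has a closed extension, by Proposition~\ref{prop:ofreeext} and Corollary~\ref{cor:closure}.
With Proposition~\ref{prop:embed}, the standard embedding test gives the first claim.

Let $K$ be closed.
Integrating $\pm1$, we find $x>\cO$ with $x'=1$ if the derivation is small, and with $x'=x^2$ otherwise.
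Both cases occur, by compositional conjugation.
By Fact~\ref{fact:val}\ref{val1}, $\dcl(x)$ is an $H_T$-subfield whose isomorphism type depends only on the case.
Its constant field is the prime model $C_0$ of $T$.
It is $\dz$-algebraic over the union of the grounded fields $\dcl_0(C_0,x,\ldots,\log_kx)$, so it is $\omega$-free.
Completeness now follows from the first claim.
\end{proof}

Together with Proposition~\ref{prop:closed}, this proves Theorem~\ref{B}.

\section{Transseries}\label{sec:T}
Let $T_0=\Th(\R_{\an})$ and $T_1=\Th(\R_{\an,\exp})$.
By Lemma~\ref{lem:pfaff}, the two preceding sections apply to $T_1$.
The field $\T_{\an,\exp}$ is an $H$-closed $H_{T_1}$-field~\cite{ADH17,Kap23}.
It is an increasing union of differential subfields $H\supseteq\R$ with the following properties~\cite[Appendix~A]{ADH17}, \cite{DMM97}.
Each $H$ is a spherically complete model of $T_0$, and it contains an element $s>\R$ such that every infinitesimal of $H$ is $\preceq s^{-r}$ for some rational $r>0$.

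\begin{lemma}\label{lem:kernel}
Let $H$ be such a subfield, let $t\in H^{>\R}$, and let $0\neq A\in H[\der]$.
Suppose $\eta\in\T^\times$, $A(\eta)\in H$, and $v\eta\notin\Gamma_H$.
Then $A$ has a zero $\zeta\in\T$ with $\eta/t\prec\zeta\preceq\eta$.
\end{lemma}
\begin{proof}
Arrange $s^\dagger=1$; we use Lemma~\ref{lem:linear} with $s$ in the role of $t$.
We may assume that $f=A(\eta)\neq0$.
The map $v\fm\mapsto v\|A_{\times\fm}\|$ is an increasing bijection, both of $\Gamma_H$ and of $\Gamma_\T$, by the Equalizer Theorem~\cite[Theorem~6.0.1]{ADH17}.
Take $\fm\in H$ with $\|A_{\times\fm}\|\asymp f$.
Since $f\preceq\|A_{\times\eta}\|$, we have $w=\eta/\fm\succ1$.

If $w\succeq s^r$ for some rational $r>0$, then $f\preceq\|A_{\times\eta}\|s^{-r}$, and Lemma~\ref{lem:linear} gives a zero $\zeta\sim\eta$.
Otherwise $w\prec t$ and $w^\dagger\prec1$, so $w^{(i)}\prec w$ for $i\geq1$.
Expanding $f=A_{\times\fm}(w)$ then gives $A(\fm)\prec f$.
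Both sides lie in $H$, so $A(\fm)\preceq fs^{-r}$ for some rational $r>0$.
Lemma~\ref{lem:linear} now gives a zero $\zeta\sim\fm$.
\end{proof}

\begin{proposition}\label{prop:Tclosed}
The $H_{T_1}$-field $\T_{\an,\exp}$ is closed.
\end{proposition}
\begin{proof}
Otherwise it has a round cut of finite order $n$ for $T_0$, realized by some $a$.
Take $t$, $P$, $B$, and $A_y$ from the proof of Proposition~\ref{prop:round} for $T_0$.
Let $H$ be a subfield as above that contains $t$, the parameters of $P$, and a point of $B$.
By spherical completeness, $a$ has a best approximation $y\in H$, and then $v(a-y)\notin\Gamma_H$.
Choose such subfields $H_0\subseteq\cdots\subseteq H_n$ whose best approximations satisfy $a-y_{k+1}\prec(a-y_k)/t$.

Take $b\in\T$ so close to $a$ that each $\epsilon_k=b-y_k$ satisfies $\epsilon_k\sim a-y_k$ and $P[b]\preceq\epsilon_kd(\epsilon_k)^{-n-1}$.
By~\eqref{eq:taylor} and Lemma~\ref{lem:linear}, there is $\eta_k\sim\epsilon_k$ with $A_{y_k}(\eta_k)=-P[y_k]\in H_k$.
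Lemma~\ref{lem:kernel} gives a zero $\zeta_k$ of $A_{y_k}$ with $\epsilon_k/t\prec\zeta_k\preceq\epsilon_k$.
Then $d(\zeta_k)\asymp d(\epsilon_k)$, so~\eqref{eq:taylor} yields $A_b(\zeta_k)\preceq\zeta_kd(\zeta_k)^{-n-1}$.
By Lemma~\ref{lem:linear}, $A_b$ has a zero $\sim\zeta_k$ for each $k\leq n$.
These $n+1$ zeros have distinct valuations, which is impossible.
\end{proof}

\begin{theorem}\label{thm:T}
Let $\cR$ be an o-minimal expansion of $\R_{\an,\exp}$ whose theory $T$ is differentially algebraic over $T_0$.
Then $\T_{\an,\exp}$ expands to an $H_T$-field with constant field $\cR$.
Every such expansion is closed, and hence model complete if $\cR$ is.
\end{theorem}
\begin{proof}
Closedness depends only on the $T_0$-reduct, so the last claim follows from Proposition~\ref{prop:Tclosed} and Theorem~\ref{thm:main}.
The iterated logarithms of any positive infinite transseries are coinitial in $\T^{>\R}$.
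So every $H_{T_1}$-subfield of $\T$ that properly contains $\R$ is $\omega$-free.

The Hardy field of $\R_{\an,\exp}$ embeds into $\T_{\an,\exp}$, and the Hardy field of $\cR$ is $\dz$-algebraic over it.
By Corollary~\ref{cor:algembed} for $T_1$, the latter embeds as well.
Zorn's lemma gives a maximal $H_T$-field $E$, extending this copy, whose $T_1$-reduct is an $H_{T_1}$-subfield of $\T_{\an,\exp}$.
Then $E$ is closed, by Corollary~\ref{cor:closure} for $T$ and Corollary~\ref{cor:algembed} for $T_1$.

Suppose $E\neq\T$.
Lemma~\ref{lem:freecut} for $T_1$ gives $a\in\T$ whose cut $q$ over $E$ is free.
Realize $q$ by $a^*$ in an $|E|^+$-saturated elementary extension $E^*$ of $E$, with constant field $C^*$.
We claim that $F=\dcl(E\langle a^*\rangle)$ has residue field $\R$.

The field $\dcl(E,C^*)$ is $\dz$-algebraic over $E$, so $q$ extends uniquely to a cut over it, and this cut is free.
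By~\eqref{eq:free}, all realizations of $q$ in $E^*$ have sequences of derivatives of the same type over $\dcl(E,C^*)$.
Let $\Phi$ be $E$-definable with $\Phi[a^*]\preceq1$.
Then $\Phi[y]$ is bounded, with the same standard part in $C^*$, for all $y\in E^*$ realizing $q$.
By saturation, this holds for all $y$ in an interval around $q$ with endpoints in $E\cup\{\pm\infty\}$.
Taking $y\in E$ shows that the standard part is real.
This proves the claim.

So $F$ is an $H_T$-field with constant field $\R$.
By~\eqref{eq:free} for $T_1$, the map $a^*\mapsto a$ embeds the $H_{T_1}$-field generated by $E$ and $a^*$ into $\T_{\an,\exp}$.
By Lemma~\ref{lem:da} and Corollary~\ref{cor:algembed} for $T_1$, this embedding extends to $F$.
This contradicts the maximality of $E$.
\end{proof}

Theorem~\ref{A} follows by Lemma~\ref{lem:pfaff}.

\section{An o-minimal theory whose $H_T$-fields have no model companion}\label{sec:counter}
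An \textbf{Abel function} is a real-analytic $A\colon(0,\infty)\to\R$ with $A'>0$ and $A(e^x)=A(x)+1$.
Abel functions exist, by a theorem of Kneser; see~\cite[Section~1.2]{CKP26}.

\begin{fact}[{\cite[Theorem~1.1 and Corollary~1.2]{CKP26}}]
For every Abel function $A$, the structure $\R_{\an,A}=(\R_{\an},A|_{[1,\infty)})$ is o-minimal and defines $\exp$.
\end{fact}

\subsection{The structure}
Fix an Abel function $A$ with $A(1)=0$, and let $E$ be its inverse.
Let $\cG$ be the universal cover of $\mathrm{PSL}_2(\R)$.
We view it as the group of increasing diffeomorphisms $g$ of $\R$ for which $\tan\pi g(s)$ is a M\"obius function of $\tan\pi s$.
It contains the translations $\tau_s$, and $\tau_m$ is central for $m\in\Z$.
So $g\circ A$ is an Abel function for each $g\in\cG$.

Let $\cR$ be the structure on $\R$ with a predicate for each set that is definable in \emph{all} the structures $\R_{\an,g\circ A}$.
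Then $\cR$ is an o-minimal expansion of $\R_{\an,\exp}$, and $T=\Th(\cR)$ has quantifier elimination.

\begin{lemma}\label{lem:expbdd}
$\cR$ is exponentially bounded.
\end{lemma}
\begin{proof}
Otherwise, some definable $\ell$ tends to infinity more slowly than every $\log_k$.
Let $g\in\cG$ not be a translation, so $g'$ has period $1$ and a unique maximum modulo $1$.
Put $h_1=A\circ\ell\circ E$ and $h_2=g\circ h_1\circ g^{-1}$.
Each $h_i$ is definable in an o-minimal structure, and both $h_i(s)$ and $s-h_i(s)$ tend to infinity.
Hence $h_i''/h_i'\to0$, and $h_1'$ has a limit $c\in[0,1]$.
By the chain rule,
\[
g'(h_1(s))/g'(s)=h_2'(g(s))/h_1'(s).
\]
Let $(\alpha,\beta)$ be a limit point of $(s,h_1(s))$ modulo $\Z^2$ as $s\to\infty$.
Replacing $s$ by $s+r$ and passing to the limit shows that $g'(\beta+cr)/g'(\alpha+r)$ does not depend on $r$.
So $c=1$ and $\alpha\equiv\beta$ modulo $\Z$.
Thus $s-h_1(s)$ tends to $0$ modulo $\Z$.
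This is impossible for a continuous function tending to infinity.
\end{proof}

The group $\cG$ acts simply transitively on $2$-jets with positive first derivative.
So for $u\in\R^3$ with $u_0>e$ and $u_1>0$, there is a unique $g_u\in\cG$ such that $E\circ g_u$ has $2$-jet $u$ at $0$.
Put
\[
\Phi(u,s)=E(g_u(s))\qquad(s>-1).
\]
For each $n$, the restriction of $\Phi$ to $s<n$ is definable in $\R_{\an,A}$.
Indeed, $g_u=A(u_0)+h$ where $h\in\cG$ fixes $0$, and these $h$, restricted to $(-1,n)$, form a family definable in $\R_{\an}$.
Replacing $A$ by $g\circ A$ does not change $\Phi$, so these restrictions are definable in $\cR$.

Let $\Sch(y)=y'''/y'-\frac32(y''/y')^2$ be the Schwarzian derivative.
The function
\[
W=\Sch(A)+2\pi^2(A')^2=\Sch(\tan\pi A)
\]
on $(1,\infty)$ is also unchanged when $A$ is replaced by $g\circ A$, so it is definable in $\cR$.
Put
\[
\Sigma(y)=\Sch(y)+W(y)(y')^2.
\]
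For real functions $y$ we have $\Sigma(y)=\Sch(\tan\pi A(y))$.
Let $\cH$ be the Hardy field of $\R_{\an,A}$, viewed as an $H_T$-field, and let $a\in\cH$ be the germ of $E$.
Then $\Sigma(\exp_na)=2\pi^2$ for all $n$.

\begin{lemma}\label{lem:near}
Let $K$ be an $H_T$-field extension of $\cH$, and let $y\in K$ with $a\leq y\leq\exp_na$.
Then $\Sigma(y)\sim2\pi^2$.
\end{lemma}
\begin{proof}
We have $y=\Phi(a,a',a'',f)$ for some $f\in K$ with $0\leq f\leq n$.
The derivation of $K$ is small, so $f',f'',f'''\prec1$.
For real functions, a solution of $\Sigma(a)=2\pi^2$ has the form $a=E\circ g$ with $g\in\cG$, and then $y(s)=E(g(s+f(s)))$.
Hence
\[
\Sigma(y)=\frac{f'''}{1+f'}-\frac32\Big(\frac{f''}{1+f'}\Big)^2+2\pi^2(1+f')^2.
\]
By the chain rule, this is an identity between definable functions of $a,a',a'',f,\ldots,f'''$, valid where $f'>-1$.
So it also holds in $K$.
\end{proof}

\subsection{An invariant type}
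For $c\in\R$, put $\theta_c(u)=(u_0,u_1,u_2+cu_1)$.
Let $u^n\in\cH^3$ be the $2$-jet of $\exp_na$.
A set \emph{separates} two points if it contains exactly one of them.

\begin{lemma}\label{lem:invariant}
For each $c\in\R$ and each $\cL$-formula $\varphi(u,w)$, there is $N$ with the following property.
For every $K\models T$ containing $\cH$ and every tuple $w$ in $K$, the set $\varphi(K,w)$ separates $u^n$ and $\theta_c(u^n)$ for at most $N$ values of $n$.
\end{lemma}
\begin{proof}
We first work in $\R$, with the family $X_w=\varphi(\R,w)$.
For $k\in\cG$ with $k(0)>1$, let $[k]$ be the $2$-jet of $E\circ k$ at $0$.
Call $h\in\cG$ \emph{negligible} if, for each $k\in\cG$, the number of integers $m$ such that $X_w$ separates $[\tau_mk]$ and $[\tau_mhk]$ is bounded independently of $w$.
Here we only count those $m$ for which both jets are defined.
The negligible elements form a subgroup.

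Fix $g,k\in\cG$.
The curve $s\mapsto[g^{-1}\tau_sgk]$ is definable in $\R_{\an,g\circ A}$, so it enters and leaves $X_w$ a bounded number of times.
Since $\tau_m$ is central, its values at $m$ and $m+r$ are $[\tau_mk]$ and $[\tau_mg^{-1}\tau_rgk]$.
So every conjugate $g^{-1}\tau_rg$ of a translation is negligible.
These conjugates generate $\cG$, which is connected with simple Lie algebra.
Hence all elements of $\cG$ are negligible.

Take $h\in\cG$ with $2$-jet $(0,1,c)$ at $0$, so $\theta_c[\tau_s]=[\tau_sh]$.
Consider the set of $s>1$ for which $X_w$ separates $[\tau_s]$ and $[\tau_sh]$.
It has a bounded number of components, by o-minimality of $\R_{\an,A}$.
It also contains a bounded number of integers.
So it contains a bounded number $N$ of points of each coset $x+\Z$.
Finally, $u^n$ is the germ of $x\mapsto[\tau_{x+n}]$.
For any $N+1$ indices $n$, the statement that no $X_w$ separates all the corresponding pairs is first-order.
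So it holds in $\cH$, and hence in $K$.
\end{proof}

\subsection{Averaging derivations}

\begin{proposition}\label{prop:insert}
Let $K$ be an $\aleph_1$-saturated $H_T$-field extension of $\cH$, and let $b\in K$ exceed all $\exp_na$.
Then some $H_T$-field extension of $K$ contains $y$ with $a<y<b$ and $\Sigma(y)=2\pi^2+2$.
\end{proposition}
\begin{proof}
Let $u$ be the class of $(u^n)$ in a nonprincipal ultrapower of $K$ over $\N$.
Then $a<u_0<b$, and
\[
\der u_0=u_1,\qquad\der u_1=u_2,\qquad\der u_2=G:=\tfrac32u_2^2/u_1+2\pi^2u_1-W(u_0)u_1^3.
\]
So $L=\dcl(K,u)$ is a pre-$H_T$-subfield of the ultrapower.

By Lemma~\ref{lem:invariant}, $u$ and $\theta_c(u)$ have the same type over $K$.
This gives an $\cL$-automorphism $\alpha_c$ of $L$ over $K$ with $\alpha_c(u)=\theta_c(u)$, whose inverse is $\alpha_{-c}$.
We claim that $\alpha_c$ preserves $\cO_L$.
Otherwise some $K$-definable $F$ has $F(u^n)\preceq1\prec F(\theta_c(u^n))$ for infinitely many $n$.
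The sets $\{|F|\leq e\}$ with $e\in\cO$ would then separate arbitrarily many pairs, contradicting Lemma~\ref{lem:invariant}.

Thus $\der_c=\alpha_c\der\alpha_{-c}$ is a $T$-derivation on $L$ that extends the derivation of $K$ and satisfies~\eqref{eq:H}.
We compute
\[
\der_cu_0=u_1,\qquad\der_cu_1=u_2+cu_1,\qquad\der_cu_2=\alpha_c(G-cu_2)=G+2cu_2+\tfrac12c^2u_1.
\]
Now equip $L$ with the derivation $\frac12(\der_2+\der_{-2})$.
It also satisfies~\eqref{eq:H}, so $L$ is still a pre-$H_T$-field extension of $K$.
For $y=u_0$ we get $y'=u_1$, $y''=u_2$, and $y'''=G+2u_1$.
That is, $\Sigma(y)=2\pi^2+2$.

It remains to embed $L$ into an $H_T$-field.
Let $f\in\cO_L$ be the class of a sequence $(f_n)$ in $\cO$.
Since $\der\cO=\der\fo$, saturation gives $\eta\in\fo$ with $|f_n'|\leq|\eta'|$ for all $n$, so $|\der f|\leq|\eta'|$.
The existence of such a bound for every $f\in\cO_L$ is preserved by conjugating with $\alpha_c$ and by averaging.
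So it also holds for the new derivation.

Let $M$ be a pre-$H_T$-field extension of $L$, and let $f\in\cO_L$ with $f'\notin\der\fo_M$.
The derivation is strictly decreasing on $\fo_M$, so the sign of $\epsilon'-f'$, for $\epsilon\in\fo_M$, defines a cut.
Given $\epsilon\in\fo_M$, we have $v(f'-\epsilon')\in(\Gamma_M^>)'$.
So there is $\zeta\in\fo_M$ with $\zeta'\asymp f'-\epsilon'$, and after multiplying $\zeta$ by a unit we have $\zeta'\sim f'-\epsilon'$.
The cut lies between $\epsilon+\zeta/2$ and $\epsilon+2\zeta$, and the corresponding correction for $\epsilon+\zeta$ is $\prec\zeta$.
So the cut is weakly immediate.
By Lemma~\ref{lem:convex} and Fact~\ref{fact:val}\ref{val2}, we can adjoin an infinitesimal integral of $f'$ to $M$ without extending the residue field.
Do this successively for all $f\in\cO_L$.
In the resulting pre-$H_T$-field, every residue class contains a constant, so it is an $H_T$-field.
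\end{proof}

\begin{theorem}\label{thm:counter}
The theory of $H_T$-fields has no model companion.
\end{theorem}
\begin{proof}
Otherwise $\cH$ has an existentially closed, $\aleph_1$-saturated $H_T$-field extension $K$.
By Lemma~\ref{lem:near}, the equation $\Sigma(y)=2\pi^2+2$ has no solution in any interval $(a,\exp_na)$ of $K$.
By saturation, it has none in some interval $(a,b)$ with $b>\exp_na$ for all $n$.
Proposition~\ref{prop:insert} then shows that $K$ is not existentially closed.
\end{proof}

\section{Future directions}\label{sec:open}
Theorems~\ref{B} and~\ref{C} do not characterize the theories $T$ whose $H_T$-fields have a model companion.
The obstruction in Section~\ref{sec:counter} comes from a projective symmetry that disappears once an Abel function is named.

\begin{question}
Let $A$ be an Abel function and let $T=\Th(\R_{\an,A})$, in a language with quantifier elimination.
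Does the theory of $H_T$-fields have a model companion?
\end{question}

The expansions of $\T$ in Theorem~\ref{thm:T} are elementarily equivalent by Theorem~\ref{thm:main}, but their construction involves choices.

\begin{question}
Are any two of these expansions isomorphic?
\end{question}

\end{document}
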